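\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[A geometric optics criterion for well-posedness]{A geometric optics criterion for the well-posedness of linear Cauchy problems with analytic time-dependent coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\bf Abstract.} In this paper we characterize the well-posed Cauchy problems for systems $\partial_tu=A(t,D_x)u$ whose coefficients are analytic in $t$ and independent of $x$. The size of the system, the space dimension and the multiplicities of the characteristics are arbitrary. The squared norm of a Fourier mode satisfies a scalar differential equation, obtained from $A$ by differentiation and linear algebra. We prove that the problem is well-posed exactly when those characteristic roots of this equation which lie in a sector around the positive axis are bounded in weak $L^1(dt)$, uniformly in the frequency. For scalar equations we give a second criterion, in terms of polynomial phases that approximately satisfy the eikonal equation. It follows that the Gevrey threshold is rational or infinite, that well-posedness in all Gevrey classes implies well-posedness, and that well-posedness is decidable for polynomial coefficients. Some examples illustrate the criteria.

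\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\partial_tu=A(t,D_x)u,\qquad s<t\le 1,\quad x\in\R^d,\\
&u(s,\cdot)=u_0,
\end{aligned}\right.
\end{equation}
where $D_x=-i\partial_x$ and the initial time $s\in[0,1]$ is arbitrary. The complex $m\times m$ matrix $A(t,\xi)$ is a polynomial in $\xi$ of degree at most $N_0$, with $N_0\ge1$. Its coefficients are real analytic in $t$ near $[0,1]$. Scalar equations
\begin{equation}\label{scal}
Pu=\partial_t^mu+\sum_{j<m}p_j(t,D_x)\partial_t^ju=0
\end{equation}
are included by taking $(u,\partial_tu,\dots,\partial_t^{m-1}u)$ as the unknown. We make no assumption on the type of the system.

The Fourier transform turns (\ref{sys}) into $y'=A(t,\xi)y$. Let $U(t,s,\xi)$ be the propagator of this equation, and set
$$
\Phi(R)=\max\{\log\|U(t,s,\xi)\|:\ 0\le s\le t\le1,\ |\xi|\le R\}.
$$
The problem is called {\it well-posed} if $\|u(t)\|_{L^2}\le C\|u(s)\|_{H^N}$ for some $C,N$ and all $s\le t$. By Plancherel's theorem this is Petrowsky's condition \cite{Pe}
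\begin{equation}\label{pet}
\Phi(R)=O(\log R)\qquad(R\to\infty).
\end{equation}
For hyperbolic problems it is the usual $C^\infty$ well-posedness, uniform in the initial time.

Condition (\ref{pet}) refers to the unknown solutions, and the basic problem is to read it off from the coefficients. For constant coefficients this was done by Petrowsky \cite{Pe} and G\aa rding \cite{Ga}: the real parts of the eigenvalues of $A(\xi)$ must be bounded above. When the coefficients depend on $t$, the eigenvalues are misleading. For instance, the operator
\begin{equation}\label{ex}
\partial_t^2-2t\partial_t\partial_x+t^2\partial_x^2-c\,\partial_x
\end{equation}
has purely imaginary characteristic roots for $c=0$, and roots with real part of order $|\xi|^{1/2}$ for $c=1$. Yet it is ill-posed for $c=0$ and well-posed for $c=1$.

Many authors have worked on this problem, mostly for weakly hyperbolic operators, where the required conditions are called {\it Levi conditions}. Necessary conditions obtained from asymptotic solutions go back to Lax \cite{La} and to Ivrii and Petkov \cite{IP}. The equation $u_{tt}=a(t)u_{xx}$ with $a\ge0$ is well-posed for analytic $a$ \cite{CJS}. For smooth $a$ it is well-posed in every Gevrey class \cite{CJS} but can be ill-posed \cite{CS}, so analyticity is a natural hypothesis. Complete characterizations are known in low order or low multiplicity. Nishitani \cite{Ni1,Ni2} treated second order equations and $2\times2$ systems in one space variable, and he allowed dependence on $x$. Wakabayashi \cite{Wa1,Wa2} treated second order operators and then characteristics of multiplicity at most three, under restrictions on the dimension or on the coefficients. For higher order equations, the conditions of \cite{CO,JT} are sufficient, and necessary under additional hypotheses. Sufficient conditions for systems are given in \cite{GR}. To our knowledge, no necessary and sufficient condition has been found for arbitrary multiplicities or for general systems. Nor has it been known whether growth strictly between polynomial and Gevrey type can occur with analytic coefficients.

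In this paper we settle both questions for (\ref{sys}). Our construction resembles one that Hu and Wang \cite{HW} used to discretize the Helmholtz equation. On each element they build a wave from the geometric optics ansatz: the phase is a polynomial fitted to the eikonal equation, and finitely many transport equations then push the residual below a tolerance fixed by the element, with constants independent of the frequency. We work in the time variable, and adapt their polynomial phases in Theorem \ref{phase}. Our elements depend on $\xi$ and may contain many wavelengths, the tolerance is the reciprocal of their length, and the eikonal equation may have complex and multiple roots. The result is an approximate factorization that is uniform in $\xi$ through all turning points.

In the energy $|y|^2$ of a single wave the oscillation cancels, so that its growth appears as a {\it real} exponent. This leads to the main criterion (Theorem \ref{main}), which is G\aa rding's condition applied to the differential equation of $|y|^2$, with the supremum in $t$ replaced by the weak $L^1$ norm. For scalar equations we also show that polynomial phases detect every failure of well-posedness (Theorem \ref{phase}).

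Several ingredients are classical. Splitting an equation along separated groups of roots is standard in asymptotic theory \cite{Wasow}, and our version resembles the Hensel lemma for differential operators \cite{Ro}. The equation for $|y|^2$ generalizes that of Appell \cite{Ap}. The removal of logarithms by a tameness argument follows \cite{Ga}. Weights given by the distance to a finite set of times depending on $\xi$ appear in \cite{Wa1}. The principle that a positive function has a real dominant exponent is familiar from Pringsheim's theorem.

The sections are arranged in the following way. Section 2 constructs the factorization and states the two criteria, which are proved in Section 3. Section 4 derives the consequences for Gevrey classes and for polynomial coefficients. Section 5 contains examples.

\section{Geometric Optics Factorization}

We write $\partial=\partial_t$. The notation $f\lesssim g$ means $f\le Cg$ with $C$ independent of $t$, $\xi$ and $R$, and $f\asymp g$ means $f\lesssim g\lesssim f$.

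\subsection{Geometric optics ansatz}

For an operator $Q=\sum q_j(t)\partial^j$ and $\nu>0$ we set
$$
\widehat Q(\tau)=\sum q_j\tau^j,\qquad \|Q\|_\nu=\|\widehat Q\|_\nu=\sum|q_j|\nu^j .
$$
For a function $\lambda$, let $Q^\lambda$ be obtained from $Q$ by replacing $\partial$ with $\partial+\lambda$. The map $Q\mapsto Q^\lambda$ preserves products, and
$$
Q(ae^{\varphi})=e^{\varphi}\,Q^{\varphi'}a .
$$
The vanishing of the zero order coefficient of $Q^{\varphi'}$ is the complete form of the eikonal equation for the phase $\varphi$. The other coefficients act on the amplitude $a$.

We need elements on which all the functions involved vary slowly. Call a set or a function {\it definable} if it is globally subanalytic. Polynomials, and functions analytic near $[0,1]$ and restricted to $[0,1]$, are definable. We use the following facts.
\begin{itemize}
\item[(D1)] First order formulas in definable objects give definable objects; this covers suprema and derivatives. The fibres of a definable family of subsets of $\R$ have a bounded number of components. From nonempty fibres of a definable family one can choose points definably \cite{DM}.
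\item[(D2)] A definable function of $R$ either vanishes for large $R$ or is asymptotic to $cR^\sigma$, with $c\ne0$ and $\sigma$ rational \cite{Dr}.
\item[(D3)] If $f(t,\xi)$ is real and definable, its domain splits into finitely many cells, whose $t$-fibres are points or open intervals. On a cell of the second kind,
$$
f=a(\xi)|t-\theta(\xi)|^{e}\,V\big(a_1(\xi)|t-\theta(\xi)|^{e_1},\dots,a_l(\xi)|t-\theta(\xi)|^{e_l}\big).
$$
Here the exponents are rational, $\theta(\xi)$ is not in the fibre, and the arguments of $V$ stay in a compact set near which $V$ is analytic and has no zeros \cite{LR,Pa}.
\end{itemize}
Below $\xi$ ranges over a definable set and may include further real parameters. Functions may be undefined at finitely many $t$ for each $\xi$.

\begin{definition}
A weight is a function $w=C_w/\delta$, where $C_w\ge1$, $\delta(t,\xi)=\operatorname{dist}(t,Z_\xi)$, and $Z_\xi\subset[0,1]$ is a definable family of finite sets containing $0$ and $1$. To enlarge $w$ is to increase $C_w$ and $Z_\xi$. The weight controls $f$ if, outside $Z_\xi$, the function $f$ is smooth in $t$ and
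$$
|\partial f|\le w|f|,\qquad |\partial^kf|\le C_kw^k|f|\quad(k\ge2).
$$
\end{definition}

By (D1) the cardinality of $Z_\xi$ is bounded. Enlarging a weight preserves control.

\begin{lemma}\label{control}
Any weight can be enlarged so that it controls finitely many given definable complex functions.
\end{lemma}

\begin{proof}
Apply (D3) to the real and imaginary parts, and add the endpoints of all fibres to $Z_\xi$. Then $|t-\theta|\ge\delta$. The operator $(t-\theta)\partial$ multiplies each argument of $V$ by a constant. Hence $|(t-\theta)^k\partial^kf|\le C_k|f|$ for every $k$.
\end{proof}

Three consequences will be used often. If $w$ controls $f$, $w_*=w(t_*)$ and $0<c\le1/2$, then
\begin{equation}\label{slow}
w(t)\le2w_*,\qquad e^{-2c}|f(t_*)|\le|f(t)|\le e^{2c}|f(t_*)|\qquad\text{for }|t-t_*|\le c/w_* .
\end{equation}
If $[s,t]$ is at distance at least $\varepsilon$ from $Z_\xi$, then
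\begin{equation}\label{intw}
\int_s^tw\le2C_w\log(1/\varepsilon).
\end{equation}
Finally, if $Q_1,Q_2$ have bounded order, $w$ controls the coefficients of $Q_2$, and $\nu\ge w$, then Leibniz' rule gives
\begin{equation}\label{leib}
\big\|\widehat{Q_1Q_2}-\widehat Q_1\widehat Q_2\big\|_\nu\lesssim\frac w\nu\,\|Q_1\|_\nu\|Q_2\|_\nu .
\end{equation}

\subsection{Construction of the phases}

The next statement provides the derivatives $\lambda_j$ of $n$ phases, each accurate up to $O(w)$. It requires no separation of the roots.

\begin{proposition}\label{fact}
Let $L=\partial^n+\sum_{j<n}a_j\partial^j$ have definable coefficients, and let $\varrho=\max_j|a_j|^{1/(n-j)}$. There are a weight $w$, definable functions $\lambda_1,\dots,\lambda_n$ and $c_{ji}$, and monic operators $M_j$ of order $j$ with definable coefficients, such that $M_0=1$, $M_n=L$ and, outside $Z_\xi$,
\begin{gather}
(\partial-\lambda_{j+1})M_j=M_{j+1}+\sum_{i\le j}c_{ji}M_i\qquad(0\le j<n),\label{chain}\\
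|c_{ji}|\lesssim w^{j+1-i},\qquad|\lambda_j|\lesssim\varrho+w.\label{sizes}
\end{gather}
\end{proposition}

The conclusion remains true when $w$ is enlarged. We record one consequence first, because it is needed in the proof. For $j<n$ write $\partial^j=\sum_{i\le j}g_{ji}M_i$, and enlarge $w$ to control the $g_{ji}$. Apply $\partial$ to this identity and use (\ref{chain}) and (\ref{sizes}). Induction on $j$ gives
\begin{equation}\label{gji}
|g_{ji}|\lesssim(\varrho+w)^{j-i}.
\end{equation}
This argument uses (\ref{chain}) only for $j\le n-2$.

We prove the proposition by induction on $n$. For $n=1$ take $\lambda_1=-a_0$. Let $n\ge2$. We may work separately on finitely many definable sets of points $(t,\xi)$, since the boundary points of their fibres can be added to $Z_\xi$.

\subsubsection{The eikonal step}

Put $\mu=-a_{n-1}/n$ and let $w$ control $\mu$. The operator $L^\mu$ has no term of order $n-1$, and its coefficient of order $j$ is $O((\varrho+w)^{n-j})$. A factorization of $L^\mu$ gives one of $L$ after $\mu$ is added to each $\lambda_j$. So we may assume $a_{n-1}=0$.

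Where $\varrho>0$, the roots of $\widehat L$ have sum zero and their largest modulus is comparable to $\varrho$. They can therefore be divided into two nonempty groups at mutual distance $\gtrsim\varrho$. Choose the division definably. It gives $\widehat L=\pi_1\pi_2$, with $\pi_i$ monic of degree $n_i\ge1$, and we work on a set where $(n_1,n_2)$ is fixed. For each polynomial $h$ of degree less than $n$, the equation
\begin{equation}\label{bez}
q_1\pi_2+\pi_1q_2=h,\qquad\deg q_i<n_i,
\end{equation}
has a unique solution, and $\|q_i\|_\varrho\lesssim\varrho^{n_i-n}\|h\|_\varrho$. To see this, rescale to $\varrho=1$. Then the coefficients of $\pi_1,\pi_2$ are bounded and their resultant is bounded away from zero.

\subsubsection{The transport steps}

Let $L_i^{(0)}$ have symbol $\pi_i$. Given $L_1^{(k)}$ and $L_2^{(k)}$, put $E^{(k)}=L-L_1^{(k)}L_2^{(k)}$, which has order less than $n$. Solve (\ref{bez}) with $h=\widehat{E^{(k)}}$, let $Q_i$ have symbol $q_i$, and set $L_i^{(k+1)}=L_i^{(k)}+Q_i$. We stop at $k=n-1$. Only finitely many definable coefficients have appeared, and we enlarge $w$ to control them all.

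On the set where $\varrho>w$, put $\eta=w/\varrho$. We claim that
$$
\|E^{(k)}\|_\varrho\lesssim\eta^{k+1}\varrho^n,\qquad\|L_i^{(k)}-L_i^{(0)}\|_\varrho\lesssim\eta\varrho^{n_i}.
$$
For $k=0$ this is (\ref{leib}). If it holds for $k$, then $\|Q_i\|_\varrho\lesssim\eta^{k+1}\varrho^{n_i}$, and
$$
E^{(k+1)}=E^{(k)}-Q_1L_2^{(k)}-L_1^{(k)}Q_2-Q_1Q_2 .
$$
In the symbol of the right side, the part $\widehat{E^{(k)}}-q_1\pi_2-\pi_1q_2$ vanishes. By (\ref{leib}) and the induction hypothesis, each remaining term is $O(\eta^{k+2}\varrho^n)$. This proves the claim. Taking $k=n-1$, we obtain monic operators $L_1,L_2$ with
\begin{equation}\label{split}
L=L_1L_2+\sum_{j<n}e_j\partial^j,\qquad|e_j|\lesssim w^n\varrho^{-j},\qquad\|L_i\|_\varrho\lesssim\varrho^{n_i}.
\end{equation}

\subsubsection{Completion of the construction}

Where $\varrho\le w$, take $\lambda_j=0$ and $M_j=\partial^j$ for $j<n$. Then $c_{n-1,i}=-a_i$, the other $c_{ji}$ vanish, and (\ref{sizes}) holds.

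Where $\varrho>w$, apply the induction hypothesis to $L_2$ and to $L_1$, with their lower coefficients extended by zero outside this set. Call the resulting operators $M_j^{(2)}$ and $M_j^{(1)}$, and let $\tilde w\ge w$ be a common weight. Put
$$
M_j=M_j^{(2)}\quad(j\le n_2),\qquad M_{n_2+j}=M_j^{(1)}L_2\quad(j<n_1),
$$
and list the $\lambda_j$ of $L_2$ before those of $L_1$. Then (\ref{chain}) and (\ref{sizes}) hold with the weight $\tilde w$ and with $L_1L_2$ in place of $M_n$. In particular (\ref{gji}) is available, after a further enlargement of $\tilde w$. The remainder in (\ref{split}) thus equals $\sum_id_iM_i$, where
$$
|d_i|\lesssim\sum_{i\le j<n}w^n\varrho^{-j}(\varrho+\tilde w)^{j-i}
\lesssim\sum_{i\le j<n}\big(w^n\varrho^{-i}+w^n\varrho^{-j}\tilde w^{j-i}\big)\lesssim\tilde w^{n-i}.
$$
The last step uses $w<\varrho$ and $w\le\tilde w$. Replacing $c_{n-1,i}$ by $c_{n-1,i}-d_i$ gives (\ref{chain}) with $M_n=L$. Proposition \ref{fact} is proved. \hfill$\Box$

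\subsection{The two criteria}

Let $H_0$ be the identity matrix. For the scalar equation (\ref{scal}) one may take $H_0=\operatorname{diag}(1,0,\dots,0)$ instead. Define Hermitian matrices by
$$
H_{j+1}=\partial_tH_j+A^*H_j+H_jA .
$$
If $y'=Ay$, the energy $f=y^*H_0y$ satisfies $\partial^jf=y^*H_jy$.

\begin{definition}\label{energy}
Let $n=n(\xi)\le m^2$ be the least integer for which $H_0,\dots,H_n$ are linearly dependent at every $t\in[0,1]$. By analyticity, $H_0,\dots,H_{n-1}$ are independent except at finitely many $t$. At all other $t$ there is a unique relation
$$
H_n+\sum_{j<n}a_j(t,\xi)H_j=0,\qquad a_j\in\R .
$$
The energy operator is $L=\partial^n+\sum_{j<n}a_j\partial^j$. We set
\begin{gather*}
r(t,\xi)=\max\Big(\{0\}\cup\big\{\re\tau:\ \widehat L(t,\xi,\tau)=0,\ |\im\tau|\le\re\tau\big\}\Big),\\
S(\xi)=\sup_{\gamma>0}\ \gamma\cdot\operatorname{meas}\{t\in[0,1]:\ r(t,\xi)\ge\gamma\},\qquad S^*(R)=\sup_{|\xi|\le R}S(\xi).
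\end{gather*}
\end{definition}

Every energy satisfies $Lf=0$. The functions $n$, $a_j$ and $r$ are definable.

\begin{theorem}\label{main}
The problem (\ref{sys}) is well-posed if and only if $\sup_\xi S(\xi)<\infty$. More precisely, there is a rational number $\sigma\ge0$ such that $1+S^*(R)\asymp R^\sigma$ for $R\ge2$. If $\sigma=0$, then $\Phi(R)=O(\log R)$. If $\sigma>0$, then for large $R$
$$
R^\sigma\lesssim\Phi(R)\lesssim R^\sigma\log R .
$$
\end{theorem}

The second criterion is stated directly for the operator $P$ in (\ref{scal}), at a fixed frequency $\xi$.

\begin{definition}
Let $I\subset[0,1]$ be a closed interval of positive length, let $\varphi$ be a complex polynomial, and write $P^{\varphi'}=\sum b_j(t)\partial^j$. We call $\varphi$ an eikonal phase on $I$ if
\begin{equation}\label{eik}
|b_0(t)|\le\sum_{j\ge1}|I|^{-j}|b_j(t)|\qquad\text{for all }t\in I .
\end{equation}
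Let $\Gamma_N(R)$ be the supremum of $0$ and of the numbers $|I|\min_I\re\varphi'$, taken over $|\xi|\le R$, all $I$, and all eikonal phases on $I$ of degree at most $N$.
\end{definition}

\begin{theorem}\label{phase}
The equation (\ref{scal}) is well-posed if and only if $\Gamma_N$ is bounded for every $N$. More precisely, with $\sigma$ as in Theorem \ref{main}, we have $\Gamma_N(R)\le C_NR^\sigma$ for $R\ge2$. If $0<\eta<\sigma$ and $N\ge m+N_0/\eta$, then $\Gamma_N(R)\gtrsim R^{\sigma-\eta}$ for large $R$.
\end{theorem}

Both theorems are proved in the next section.

\begin{remark}
The criterion of Theorem \ref{main} involves no solution of a differential equation and no auxiliary symmetrizer. It uses the derivatives of $A$ of order less than $m^2$ and the roots of one polynomial. The weak norm cannot be replaced by the $L^1$ norm; see Subsection 5.2.
\end{remark}

\section{The verification of the criteria}

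\subsection{Auxiliary results}

In the first two lemmas $L$ is any operator as in Proposition \ref{fact}. We put
$$
\alpha=\max(0,\re\lambda_1,\dots,\re\lambda_n)
$$
and assume that $w$ controls each $\re\lambda_k$. The first lemma compares the eikonal equation with the factorization.

\begin{lemma}\label{symbol}
Let $\lambda$ be a definable function, which may depend on additional parameters. Put
$$
\pi(\tau)=\prod_{k=1}^n(\tau+\lambda-\lambda_k),\qquad D=\prod_{k=1}^n\big(\nu+|\lambda-\lambda_k|\big).
$$
After enlarging $w$ we have, for every $\nu\ge w$,
$$
\big\|\widehat{L^\lambda}-\pi\big\|_\nu\lesssim\frac w\nu D,\qquad2^{-n}D\le\|\pi\|_\nu\le D .
$$
\end{lemma}

\begin{proof}
Let $h_j$ be the symbol of $M_j^\lambda$, and let $w$ control its coefficients. Let $\pi_j$ and $D_j$ be the products of the first $j$ factors of $\pi$ and $D$. By (\ref{chain}),
$$
h_{j+1}=(\tau+\lambda-\lambda_{j+1})h_j+\partial_th_j-\sum_{i\le j}c_{ji}h_i .
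$$
Suppose $\|h_i-\pi_i\|_\nu\lesssim(w/\nu)D_i$ for $i\le j$, which is trivial for $j=0$. Then $\|h_i\|_\nu\lesssim D_i$. Hence
$$
\|\partial_th_j\|_\nu\lesssim wD_j\le\frac w\nu D_{j+1},\qquad
\|c_{ji}h_i\|_\nu\lesssim w^{j+1-i}D_i\le\frac w\nu D_{j+1},
$$
and the estimate follows for $j+1$. The bound $\|\pi\|_\nu\le D$ is clear. By Jensen's formula the geometric mean of $|\pi|$ on $|\tau|=\nu$ equals $\prod\max(\nu,|\lambda-\lambda_k|)$, which gives the lower bound.
\end{proof}

If $Lf=0$ and $\nu>0$ is constant, (\ref{chain}) shows that the vector $z=(\nu^{-j}M_jf)_{0\le j<n}$ satisfies
\begin{equation}\label{zsys}
z'=\big(\operatorname{diag}(\lambda_1,\dots,\lambda_n)+E\big)z,\qquad\|E\|\lesssim\nu\quad\text{where }w\le2\nu .
\end{equation}
The same holds almost everywhere with $\nu=w(t)$, because $|w'|\le w^2$. Next we show that a large value of $\alpha$ produces an exact growing wave.

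\begin{lemma}\label{grow}
There is a constant $C$ with the following property. Let $t_*\notin Z_\xi$, $w_*=w(t_*)$, $\alpha_*=\alpha(t_*)\ge Cw_*$ and $t^*=t_*+1/(32nw_*)$. Then $Lf=0$ has a solution on $[t_*,t^*]$ whose vector $z$, formed with $\nu=w_*$, satisfies
$$
|z(t_*)|=1,\qquad\log|z(t^*)|\ge\frac{\alpha_*}{64nw_*}.
$$
\end{lemma}

\begin{proof}
One of the $n$ numbers $\re\lambda_k(t_*)$ equals $\alpha_*$. So there is $\theta\in[\alpha_*/2,\alpha_*]$ at distance at least $\alpha_*/(4n)$ from all of them. By (\ref{slow}) with $c=1/(32n)$, each $\re\lambda_k$ keeps its sign on $[t_*,t^*]$, and the positive ones change by at most $4c\alpha_*$. Hence $|\re\lambda_k-\theta|\ge\alpha_*/(8n)$ on this interval.

Let $G(z)=\sum_j\pm|z_j|^2$, where the sign of the $j$-th term is that of $\re\lambda_{j+1}-\theta$. If $C$ is large, (\ref{zsys}) gives
$$
\frac d{dt}G(z)\ge2\theta G(z)+2\Big(\frac{\alpha_*}{8n}-\|E\|\Big)|z|^2\ge2\theta G(z).
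$$
Let $z(t_*)$ be a coordinate vector with $G(z(t_*))=1$. Then
$$
|z(t^*)|^2\ge G(z(t^*))\ge e^{\alpha_*(t^*-t_*)}.\qedhere
$$
\end{proof}

Passing between $z$ and $y$ costs factors for which we have no uniform bound. The last lemma shows that their definability is enough.

\begin{lemma}\label{logs}
Let $F\ge0$ and $g\ge2$ be definable functions of $(t,\xi)$ with $F\lesssim\Phi(|\xi|)+\log g$. Then $F^*(R)=\sup_{t,\,|\xi|\le R}F$ is finite. Moreover, for $R\ge2$ and some rational $\sigma\ge0$,
$$
F^*(R)\lesssim\Phi(R)+\log R,\qquad1+F^*(R)\asymp R^\sigma .
$$
\end{lemma}

\begin{proof}
Suppose $F^*(R_1)=\infty$. For each $x>0$ choose definably a point with $|\xi|\le R_1$ and $F\ge x$. By (D2), $g\le x^N$ at this point for some $N$ and all large $x$. Then $x\lesssim\Phi(R_1)+\log x$, which is impossible. So $F^*$ is finite.

Now choose definably, for each $R$, a point with $|\xi|\le R$ and $F\ge F^*(R)-1$. There $g\le R^N$ for some $N$ and all large $R$. This gives the first estimate. The second follows from (D2), since $F^*$ is definable and nondecreasing.
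\end{proof}

\subsection{The lower bound}

Let $L$ be the energy operator. We apply Proposition \ref{fact} on each of the finitely many sets where $n(\xi)$ is constant. Enlarge $w$ so that it controls the $a_j$, the $\re\lambda_k$ and $r$, and so that Lemma \ref{symbol} holds with $\lambda=0$. Let $Z_\xi$ also contain the points where $H_0,\dots,H_{n-1}$ are dependent.

We first note that
\begin{equation}\label{Sw}
S(\xi)\asymp\sup_t\,r/w .
\end{equation}
Indeed, by (\ref{slow}) we have $r\ge r(t_*)/e$ on an interval of length $1/w_*$, so $r\le eSw$. Conversely, if $r\le Fw$, then the set $\{r\ge\gamma\}$ lies within distance $C_wF/\gamma$ of $Z_\xi$. Its measure is thus $\lesssim F/\gamma$.

Next we compare $r$ with $\alpha$. Let $\tau$ be a root of $\widehat L$ with $|\im\tau|\le\re\tau$ and $|\tau|\ge w$. Lemma \ref{symbol} with $\nu=|\tau|$ gives
$$
\prod_k\frac{|\tau-\lambda_k|}{|\tau|+|\lambda_k|}\lesssim\frac w{|\tau|}.
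$$
If $|\tau|/w$ exceeds a suitable constant, one factor is at most $1/9$. For that index $|\tau-\lambda_k|\le|\tau|/4$, and so $\re\lambda_k\ge\frac12\re\tau$. Therefore
\begin{equation}\label{ralpha}
r\lesssim\alpha+w .
\end{equation}

Now let $f$ be the solution in Lemma \ref{grow}. The matrices $H_j(t_*)$, $j<n$, are independent. So there is a complex matrix $\rho$ with $\tr(H_j(t_*)\rho)=\partial^jf(t_*)$ for $j<n$, and we take the one of least Frobenius norm. Write $U=U(t,t_*,\xi)$. The function $\tr(H_0U\rho U^*)$ has $j$-th derivative $\tr(H_jU\rho U^*)$. It solves the same equation as $f$ and has the same initial data, so it equals $f$.

The linear maps $z(t_*)\mapsto\rho$ and $U\rho U^*|_{t=t^*}\mapsto z(t^*)$ depend definably on $(t_*,\xi)$. Consequently
$$
|z(t^*)|\le g(t_*,\xi)\,\|U(t^*,t_*,\xi)\|^2
$$
with a definable $g\ge2$. Lemma \ref{grow} now yields $\alpha/w\lesssim\Phi(|\xi|)+\log g$, and this is trivial where $\alpha<Cw$. By (\ref{ralpha}), Lemma \ref{logs} applies to $F=r/w$. Together with (\ref{Sw}) it gives
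\begin{equation}\label{lower}
S^*(R)\lesssim\Phi(R)+\log R,\qquad1+S^*(R)\asymp R^\sigma\qquad(R\ge2).
\end{equation}

\subsection{The upper bound}

We keep the same weight. Fix $\xi$ and put $\omega=2+|\xi|$ and $\varepsilon=c_0\omega^{-N_0}$. The constant $c_0$ is chosen so small that $\varepsilon\|A\|$ is small. We shall prove
\begin{equation}\label{upper}
\log\|U(t,s,\xi)\|\lesssim(1+S(\xi))\log\omega\qquad(s\le t).
\end{equation}
On intervals of length $O(\varepsilon)$ the propagator is bounded, and $Z_\xi$ has boundedly many points. So it suffices to treat the case
\begin{equation}\label{inner}
t_0+\varepsilon\le s\le t-\varepsilon,\qquad t\le t_1-\varepsilon,
\end{equation}
where $(t_0,t_1)$ is a component of $[0,1]\setminus Z_\xi$.

Let $y'=Ay$ and $f=y^*H_0y\ge0$. Then
\begin{equation}\label{obs}
|y(t)|^2\lesssim\varepsilon^{1-2m}\int_{t-\varepsilon}^tf .
\end{equation}
This is clear if $H_0$ is the identity. In the scalar case $f=|u|^2$, and we put $v=(\varepsilon^j\partial^ju(t))_{j<m}$. On $[t-\varepsilon,t]$ the function $u$ differs from its Taylor polynomial of degree $m-1$ by $O(c_0|v|)$. The equivalence of norms on such polynomials gives $\varepsilon|v|^2\lesssim\int_{t-\varepsilon}^t|u|^2$, which implies (\ref{obs}).

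We test the equation $Lf=0$ against a wave with a real phase. Let $K=C_1(1+S(\xi))$ with a large constant $C_1$, and define on $(t_0,t_1)$
$$
\chi(x)=\Big(\frac{t_1-x}{x-t_0}\Big)^K,\qquad\gamma(x)=-\frac{\chi'(x)}{\chi(x)}=\frac K{x-t_0}+\frac K{t_1-x}.
$$
Then $K/\delta\le\gamma\le2K/\delta$ and $|\partial^k\gamma|\le k!\,\gamma\delta^{-k}$. Since $r\le eSw$, for large $C_1$ we have $\gamma>2r$, and $w/\gamma$ is as small as we wish.

The disc $|\tau-\gamma|\le\gamma/2$ lies in the sector $|\im\tau|\le\re\tau$, and $\re\tau>r$ on it. So it contains no root of $\widehat L$, and each root $\tau_k$ satisfies $|\gamma-\tau_k|\ge(\gamma+|\tau_k|)/5$. Moreover $\widehat L$ is real and monic and has no root in $[\gamma,\infty)$. With $a_n=1$ we conclude that
\begin{equation}\label{pos}
\widehat L(\gamma)\ge5^{-n}\prod_k(\gamma+|\tau_k|)\ge5^{-n}\sum_{j\le n}|a_j|\gamma^j .
\end{equation}
Because $w$ controls $a_j$, Leibniz' rule gives
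$$
(-\partial)^i(a_j\chi)=a_j\chi\gamma^i+O\big(|a_j|\chi\gamma^{i-1}w\big)\qquad(i\le n).
$$
Put $B=\sum_{j\le n}|a_j|$. For large $C_1$, the last formula and (\ref{pos}) imply
$$
\sum_{j\le n}(-\partial)^j(a_j\chi)\gtrsim B\chi .
$$

Now integrate $\chi Lf=0$ by parts over $[s,t_1)$. The coefficients $a_j$ grow at most like $(t_1-x)^{-C_w}$, and we may assume $K>C_w+n$. So the boundary terms at $t_1$ vanish. Since $f\ge0$, we obtain
$$
\int_{t-\varepsilon}^tfB\chi\le\int_s^{t_1}fB\chi\lesssim B(s)\chi(s)\gamma(s)^n\max_{j<n}|\partial^jf(s)| .
$$
On $[s,t]$ we have $\chi\ge\varepsilon^{2K}\chi(s)$ by (\ref{inner}), and $B\ge\varepsilon^{2C_w}B(s)$ by (\ref{intw}). Also $\gamma(s)\le2K/\varepsilon$ and $|\partial^jf(s)|\le\|H_j\||y(s)|^2\lesssim\omega^{nN_0}|y(s)|^2$. Combining these bounds with (\ref{obs}) gives $|y(t)|^2\le\omega^{CK}|y(s)|^2$. This proves (\ref{upper}).

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} By (\ref{lower}) and (\ref{upper}) we have $\Phi(R)\lesssim R^\sigma\log R$ for $R\ge2$. If $\sigma=0$, this is (\ref{pet}). If $\sigma>0$, the term $\log R$ in (\ref{lower}) can be absorbed for large $R$. Then $\Phi(R)\gtrsim R^\sigma$, and (\ref{pet}) fails. \hfill$\Box$

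\subsection{Polynomial phases}\mbox{}

\noindent{\bf Proof of Theorem \ref{phase}.} We now apply Proposition \ref{fact} to $L=P$, so that $n=m$ and $\varrho\lesssim\omega^{N_0}$. Enlarge $w$ so that it controls every $\lambda_k$ and $\re\lambda_k$, so that (\ref{gji}) holds, and so that Lemma \ref{symbol} holds for each choice $\lambda=\lambda_k$. Put $F=\alpha/w$.

{\it Step 1: $1+F^*(R)\asymp R^\sigma$.} The vectors $z$ and $y$ are related by a definable invertible matrix. Lemmas \ref{grow} and \ref{logs} therefore give
$$
F^*(R)\lesssim\Phi(R)+\log R,\qquad1+F^*(R)\asymp R^{\sigma'}
$$
for some $\sigma'\ge0$. Conversely, take $\nu=w(t)$ in (\ref{zsys}). For $|\xi|\le R$ we get $|z|'\le(F^*(R)+C)w|z|$. On an interval satisfying (\ref{inner}), the matrices relating $z$ and $y$ are bounded by a power of $\omega$, because (\ref{gji}) bounds a unipotent triangular matrix and hence its inverse. So (\ref{intw}) gives $\Phi(R)\lesssim(1+F^*(R))\log R$. Both $\sigma$ and $\sigma'$ are thus the limit of $\log(\Phi(R)+\log R)/\log R$, and they are equal.

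{\it Step 2: the upper bound for $\Gamma_N$.} Apply Lemma \ref{symbol} with $\lambda=\varphi'$, regarding the coefficients of $\varphi$ as additional parameters. This gives a weight $w_N\ge w$. In this step the constants may depend on $N$.

Let $\varphi$ be an eikonal phase on $I$. The exceptional set of $w_N$ has boundedly many points, so $w_N(t)\lesssim1/|I|$ at some $t\in I$. Put $\nu=K/|I|$ with a large constant $K$, and suppose that $|\varphi'(t)-\lambda_k(t)|\ge\nu$ for all $k$. Then $|\pi(0)|\ge2^{-m}D$, and Lemma \ref{symbol} gives at the point $t$
$$
|b_0|\ge\Big(2^{-m}-\frac CK\Big)D,\qquad\sum_{j\ge1}|I|^{-j}|b_j|\le\frac1K\|P^{\varphi'}\|_\nu\le\frac CKD .
$$
For large $K$ this contradicts (\ref{eik}). Hence
$$
\re\varphi'(t)\le\alpha(t)+K/|I|\lesssim(1+F^*(R))/|I|,
$$
and $\Gamma_N(R)\lesssim R^\sigma$.

{\it Step 3: the lower bound for $\Gamma_N$.} Let $0<\eta<\sigma$ and let $R$ be large. By Step 1 there are $\xi$, $t_*$ and $k$ such that $|\xi|\le R$ and $\lambda=\lambda_k$ satisfies $\re\lambda(t_*)\gtrsim R^\sigma w_*$. Put
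$$
\nu=R^\eta w_*,\qquad I=[t_*,t_*+1/\nu].
$$
Let $\varphi'$ be the Taylor polynomial of $\lambda$ at $t_*$ of degree $N-1$. On $I$ we have $|\partial^N\lambda|\lesssim R^{N_0}w_*^{N+1}$ by (\ref{sizes}) and (\ref{slow}). Since $N\ge m+N_0/\eta$, it follows that
$$
|\partial^i(\varphi'-\lambda)|\lesssim R^{N_0-\eta(N-i)}w_*^{i+1}\le w_*^{i+1}\qquad(0\le i\le m).
$$
Expanding $P^{\varphi'}=(P^\lambda)^{\varphi'-\lambda}$, we get $\|P^{\varphi'}-P^\lambda\|_\nu\lesssim R^{-\eta}\|P^\lambda\|_\nu$. Lemma \ref{symbol} for $\lambda=\lambda_k$ then shows that
$$
\big\|\widehat{P^{\varphi'}}-\pi\big\|_\nu\lesssim R^{-\eta}D\qquad\text{on }I .
$$
Here $\pi(0)=0$ and $\|\pi\|_\nu\ge2^{-m}D$. So $|b_0|\lesssim R^{-\eta}D$, while $\sum_{j\ge1}\nu^j|b_j|\gtrsim D$. Thus $\varphi$ is an eikonal phase on $I$ when $R$ is large. Finally, $\re\varphi'\gtrsim R^\sigma w_*$ on $I$ by (\ref{slow}), and therefore $\Gamma_N(R)\gtrsim R^{\sigma-\eta}$. \hfill$\Box$

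\section{Gevrey classes and algebraic Levi conditions}

Let $\kappa\ge1$. We say that (\ref{sys}) is well-posed in the Gevrey class of index $\kappa$ if for every $\rho>0$ there is $C_\rho$ such that
$$
\|u(t)\|_{L^2}\le C_\rho\big\|e^{\rho|D_x|^{1/\kappa}}u(s)\big\|_{L^2}\qquad(0\le s\le t\le1).
$$

\begin{theorem}
The problem (\ref{sys}) is well-posed in the Gevrey class of index $\kappa$ if and only if $\kappa\sigma<1$. In particular, if it is well-posed in every Gevrey class, then it is well-posed.
\end{theorem}

\begin{proof}
By Plancherel's theorem the definition says that $\Phi(R)=o(R^{1/\kappa})$. By Theorem \ref{main} this holds exactly when $\sigma<1/\kappa$.
\end{proof}

By \cite{CJS,CS} the second statement is false for smooth coefficients. The next theorem shows that, for polynomial coefficients, the Levi conditions amount to finitely many polynomial inequalities.

\begin{theorem}
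Fix $m$, $d$ and a bound for the degrees. Among the matrices $A$ that are polynomial in $(t,\xi)$, those for which (\ref{sys}) is well-posed form a semialgebraic set, and a description of this set can be computed. If the coefficients of $A$ are algebraic numbers, then well-posedness is decidable and $\sigma$ is computable.
\end{theorem}

\begin{proof}
By Definition \ref{energy}, the statement $r(t,\xi)\ge\gamma$ is an explicit first order formula over the real field. Its variables are $t$, $\xi$, $\gamma$ and the real and imaginary parts of the coefficients of $A$. Let $\tilde S(R)$ be the supremum of $0$ and of the numbers $\gamma|I|$, taken over $|\xi|\le R$ and over the intervals $I$ on which $r\ge\gamma$. For each $A$, the proof of (\ref{Sw}) shows that $\tilde S\asymp S^*$.

Boundedness of $\tilde S$ is a first order condition. So the claims about well-posedness follow from Theorem \ref{main} and effective quantifier elimination \cite{BPR}. For each rational $\sigma'$, the statement $1+\tilde S(R)\asymp R^{\sigma'}$ on $R\ge2$ is also first order. Testing the rationals in turn finds $\sigma$.
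\end{proof}

\section{Examples}

\subsection{Example 1: constant coefficients}

If $A$ does not depend on $t$, then $\widehat L$ is the minimal polynomial of $H_0$ under the map $H\mapsto A^*H+HA$. Each root is a sum $\lambda+\overline{\lambda'}$, where $\lambda,\lambda'$ are eigenvalues of $A$. Each number $2\re\lambda$ is a root, since $e^{2t\re\lambda}$ is an energy. Hence $S(\xi)=2\max(0,\max\re\lambda)$, and Theorem \ref{main} reduces to the theorem of Petrowsky and G\aa rding.

\subsection{Example 2: second order equations}

Consider $u''+V(t,\xi)u=0$, where $V=V_1+iV_2$, with the energy $f=|u|^2$. Direct differentiation gives
$$
(\partial^3+4V_1\partial+2V_1')f=-4V_2\im(u'\bar u),\qquad\partial\im(u'\bar u)=-V_2f .
$$
If $V_2(\cdot,\xi)\equiv0$, then $L$ is Appell's operator $\partial^3+4V_1\partial+2V_1'$. Otherwise
$$
L=(\partial-V_2'/V_2)(\partial^3+4V_1\partial+2V_1')-4V_2^2 .
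$$
Write $2\sqrt{-V}=X+iY$ with $X\ge0$, and let $w$ control $V_1$ and $V_2$. For $|\tau|\ge w$, the polynomial $\tau\widehat L$ in the first case, or $\widehat L$ in the second, equals
$$
(\tau^2-X^2)(\tau^2+Y^2)+O\big(w|\tau|(|\tau|^2+X^2+Y^2)\big).
$$
In the sector we have $|\tau^2+Y^2|\gtrsim|\tau|^2+Y^2$, so $r\lesssim X+w$. Rouch\'e's theorem on the circle $|\tau-X|=X/2$ gives $X\lesssim r+w$. The problem is therefore well-posed exactly when $\re\sqrt{-V}$ is bounded in weak $L^1(dt)$, uniformly in $\xi\in\R^d$. The case $V\ge0$ recovers the analytic result of \cite{CJS}.

For $u_{tt}=t^{2l}u_{xx}+t^ku_x$ we find $X\asymp\min(t^{k-l},|t^k\xi|^{1/2})$. This is bounded in weak $L^1$ exactly when $k\ge l-1$. For $k<l-1$ we get
$$
\sigma=\frac{l-k-1}{2l-k},
$$
in agreement with Ivrii's Gevrey index \cite{Iv}. In the well-posed case $k=l-1$, the $L^1$ norm of $X$ grows like $\log|\xi|$.

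\subsection{Example 3: the operator (\ref{ex})}

After the Fourier transform, the substitution $u=e^{it^2\xi/2}v$ gives $v''+i(1-c)\xi v=0$ and leaves the energy unchanged. For $c=1$ we have $L=\partial^3$ and $S=0$. For $c=0$ and $\xi\ne0$ we have $L=\partial^4-4\xi^2$, so $S(\xi)=\sqrt{2|\xi|}$ and $\sigma=1/2$. In the latter case the quadratic polynomial $\varphi=it^2\xi/2+t\sqrt{-i\xi}$ satisfies $b_0=0$. It is an eikonal phase on $[0,1]$ which exhibits the ill-posedness.

\section{Conclusion}

We have factored ordinary differential operators by a finite geometric optics construction, with errors that are uniform in the frequency. From this we have obtained a necessary and sufficient condition for the well-posedness of every system $\partial_tu=A(t,D_x)u$ with analytic coefficients, and a second such condition for scalar equations. The same quantities determine the exact Gevrey threshold, which is rational or infinite. The results concern well-posedness uniformly in the initial time. The proofs rely on the Fourier transform in $x$, and they do not cover coefficients that depend on the space variables.

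\begin{thebibliography}{99}

\bibitem{Ap} P. Appell, Sur la transformation des \'equations diff\'erentielles lin\'eaires, C. R. Acad. Sci. Paris, 91 (1880), 211--214.

\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy, Algorithms in Real Algebraic Geometry, 2nd ed., Springer, 2006.

\bibitem{CJS} F. Colombini, E. Jannelli and S. Spagnolo, Well-posedness in the Gevrey classes of the Cauchy problem for a non-strictly hyperbolic equation with coefficients depending on time, Ann. Scuola Norm. Sup. Pisa (4), 10 (1983), 291--312.

\bibitem{CO} F. Colombini and N. Orr\`u, Well-posedness in $C^\infty$ for some weakly hyperbolic equations, J. Math. Kyoto Univ., 39 (1999), 399--420.

\bibitem{CS} F. Colombini and S. Spagnolo, An example of a weakly hyperbolic Cauchy problem not well posed in $C^\infty$, Acta Math., 148 (1982), 243--253.

\bibitem{Dr} L. van den Dries, A generalization of the Tarski--Seidenberg theorem, and some nondefinability results, Bull. Amer. Math. Soc., 15 (1986), 189--193.

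\bibitem{DM} L. van den Dries and C. Miller, Geometric categories and o-minimal structures, Duke Math. J., 84 (1996), 497--540.

\bibitem{Ga} L. G\aa rding, Linear hyperbolic partial differential equations with constant coefficients, Acta Math., 85 (1951), 1--62.

\bibitem{GR} C. Garetto and M. Ruzhansky, On $C^\infty$ well-posedness of hyperbolic systems with multiplicities, Ann. Mat. Pura Appl., 196 (2017), 1819--1834.

\bibitem{HW} Q. Hu and Z. Wang, A geometric optics ansatz-based plane wave method for two dimensional Helmholtz equations with variable wave numbers, arXiv preprint, 2020.

\bibitem{Iv} V. Ya. Ivrii, Cauchy problem conditions for hyperbolic operators with characteristics of variable multiplicity for Gevrey classes, Siberian Math. J., 17 (1976), 921--931.

\bibitem{IP} V. Ya. Ivrii and V. M. Petkov, Necessary conditions for the Cauchy problem for non-strictly hyperbolic equations to be well-posed, Russian Math. Surveys, 29:5 (1974), 1--70.

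\bibitem{JT} E. Jannelli and G. Taglialatela, Homogeneous weakly hyperbolic equations with time dependent analytic coefficients, J. Differential Equations, 251 (2011), 995--1029.

\bibitem{La} P. D. Lax, Asymptotic solutions of oscillatory initial value problems, Duke Math. J., 24 (1957), 627--646.

\bibitem{LR} J.-M. Lion and J.-P. Rolin, Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles, Ann. Inst. Fourier, 47 (1997), 859--884.

\bibitem{Ni1} T. Nishitani, A necessary and sufficient condition for the hyperbolicity of second order equations with two independent variables, J. Math. Kyoto Univ., 24 (1984), 91--104.

\bibitem{Ni2} T. Nishitani, Hyperbolicity of two by two systems with two independent variables, Comm. Partial Differential Equations, 23 (1998), 1061--1110.

\bibitem{Pa} A. Parusi\'nski, Lipschitz stratification of subanalytic sets, Ann. Sci. \'Ecole Norm. Sup., 27 (1994), 661--696.

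\bibitem{Pe} I. G. Petrowsky, \"Uber das Cauchysche Problem f\"ur ein System linearer partieller Differentialgleichungen im Gebiete der nichtanalytischen Funktionen, Bull. Univ. \'Etat Moscou, S\'er. Int. A, 1:7 (1938), 1--74.

\bibitem{Ro} P. Robba, Lemmes de Hensel pour les op\'erateurs diff\'erentiels. Application \`a la r\'eduction formelle des \'equations diff\'erentielles, Enseign. Math., 26 (1980), 279--311.

\bibitem{Wa1} S. Wakabayashi, On the Cauchy problem for hyperbolic operators of second order whose coefficients depend only on the time variable, J. Math. Soc. Japan, 62 (2010), 95--133.

\bibitem{Wa2} S. Wakabayashi, On the Cauchy problem for hyperbolic operators with triple characteristics whose coefficients depend only on the time variable, series of preprints.

\bibitem{Wasow} W. Wasow, Linear Turning Point Theory, Springer, 1985.

\end{thebibliography}

\end{document}
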